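# Smooth moduli and the Montgomery–Vaughan–Wooley conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Generalised Riemann Hypothesis, we disprove the conjecture of Montgomery, Vaughan and Wooley on the size of Gauss sums with $k$th powers. Unconditionally, we find subgroups of $\mathbb F_p^*$ of order $(2e^\gamma-o(1))\log p$ whose exponential sums have no cancellation. The lattice behind these examples also leads to an unconditional proof that the roots of unity form a Sidon set, which answers a question of Ramsey and Graham.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$. For a prime $p$, a divisor $k$ of $p-1$ and $p\nmid a$, put
$$S_k(a,p)=\sum_{x\bmod p}e(ax^k/p)=1+k\sum_{g\in G}e(ag/p),$$
where $G\le\mathbb F_p^*$ has index $k$. In 1995 Montgomery, Vaughan and Wooley [MVW] (see also [HK]) conjectured that
$$|S_k(a,p)|\le(1+\eta)\,(2kp\log kp)^{1/2},\qquad \eta\to0\ \text{ as }k,\ p/k\to\infty. \tag{1}$$
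In particular, $G$ should be equidistributed once $|G|/\log p\to\infty$.

**Previous results.** The classical bound is $|S_k(a,p)|\le(k-1)\sqrt p$. It was improved for large $k$ by Heath-Brown and Konyagin [HK], and Bourgain, Glibichuk and Konyagin [BGK] proved cancellation for $|G|>p^\varepsilon$. In the other direction, Dirichlet's principle gives subgroup sums of size $(1-o(1))|G|$ when $|G|=o(\log p)$. For $|G|\le u\log p$, sums of size $\gg_u|G|$ are known [Ko]. I know of no earlier result, conditional or not, that contradicts (1).

**New results.** For $1/2\le\theta<1$, let $\mathrm Z(\theta)$ be the hypothesis that no $L$-function of a unitary Hecke character, of finite or infinite order, vanishes in $\Re s>\theta$. Thus $\mathrm Z(1/2)$ is GRH. Let $\gamma$ be Euler's constant.

**Theorem 1.** *Assume $\mathrm Z(\theta)$. There is a sequence of triples $(k,p,a)$ with $k\to\infty$ such that*
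$$k=\bigl(4e^\gamma(1-\theta)+o(1)\bigr)\log p,\qquad S_k(a,p)=-(1+o(1))\,k\sqrt p .$$
*Consequently (1) is false if $\mathrm Z(\theta)$ holds for some $\theta<1-e^{-\gamma}/2=0.719\ldots$. Under GRH it fails by a factor of at least $e^{\gamma/2}=1.334\ldots$.*

A *primorial* is a number $n=\prod_{q\le y}q$. The letter $q$ always denotes a prime. The remaining results are unconditional.

**Theorem 2.** *Let $0<\varepsilon<1$ and let $n$ be a sufficiently large primorial. For every prime $p\equiv1\pmod n$ with $n\le(2e^\gamma-\varepsilon)\log p$, the subgroup $G$ of order $n$ satisfies*
$$\max_{p\nmid a}\ \Re\sum_{g\in G}e(ag/p)\ge(1-\varepsilon)n .$$

By the Siegel–Walfisz theorem, there are such primes with $n\sim(2e^\gamma-\varepsilon)\log p$.

**Proposition 3.** *Let $\Phi_n$ be the $n$th cyclotomic polynomial. If $n$ is large and $p=\Phi_n(2)$ is prime, then $G=\langle2\rangle$ has order $n$, and for some $a$ prime to $p$,*
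$$\Bigl|\sum_{g\in G}e(ag/p)-n\Bigr|\le2\pi\,2^{\omega(n)}=o(n).$$

Here $\log p=\varphi(n)\log2+O(1)$. Since $3>4\log2$, conjecture (1) would force $\Phi_n(2)$ to be composite for every large multiple $n$ of $6$. Even the equidistribution statement would force it to be composite whenever $n/\varphi(n)$ is large.

Theorem 2 comes from linear relations among complex roots of unity. Our last theorem limits these relations. A set $A\subset\mathbb C$ is *quasi-independent* if its finite subsets have distinct sums. By Pisier's theorem [P], a set $E\subset\mathbb C\setminus\{0\}$ is Sidon in the discrete group $\mathbb C$ if and only if, for some $\delta>0$, every finite $B\subset E$ has a quasi-independent subset of size at least $\delta|B|$.

Ramsey and Graham [RG1, RG2] asked whether the set of all roots of unity is Sidon. They proved it for roots whose orders are built from a set of primes with convergent reciprocal sum. For the group $\mu_n$ of $n$th roots, the known quasi-independent subsets had, to my knowledge, size of order $\varphi(n)$. This can be as small as $n/\log\log n$.

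**Theorem 4.** *There is an absolute $\delta>0$ such that every finite set $B$ of roots of unity has a quasi-independent subset of size at least $\delta|B|$. Hence the roots of unity form a Sidon set.*

**What is not proved.** Theorem 1 is conditional. The recent zero-free half-planes near $\Re s>7/8$ [O, L] concern characters of finite order and do not reach $0.719$. Also, Theorem 1 does not refute the weaker form of (1) with an unspecified constant.

**Method.** Garaev and Shparlinski [GS] make short Kloosterman sums large by choosing a prime congruent to $-1$ modulo the least common multiple of the smooth numbers. A cheap condition at the small primes then controls a large share of the terms. They mention (1) as an expected contrast to this behaviour.

We apply their idea to (1) itself. Take $k=n\ell$, where $n$ is a primorial and $\ell\equiv-1\pmod{4n}$ is prime. Then choose $p$ so that every $y$-smooth number is a $k$th power. The Hasse–Davenport relations at the primes $q\le y$ determine all but a small proportion of the Gauss sums in $S_k(a,p)$. Aligning all of them therefore costs much less than a Gaussian model predicts.

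Throughout, put $\rho(n)=\varphi(n)/n$ and $\beta=e^{-\gamma}/2=0.2807\ldots$.

## 2. The lattice of relations

Let $n$ be a squarefree divisor of $k$ with $(n,k/n)=1$. Call a nonempty set $X\subset\mathbb Z/k\mathbb Z$ *$n$-admissible* if it is closed under $j\mapsto j+k/q$ and $j\mapsto qj$ for every $q\mid n$. Let $[j]$, for $j\in X$, be the standard orthonormal basis of $\mathbb Z^X$.

Fix $\kappa\in\{0,1\}$. Let $R=R_n(X)$ be the lattice generated by
$$r_q(j)=\sum_{i=0}^{q-1}[j+ik/q]-\kappa[qj]\qquad(q\mid n,\ j\in X).$$
For $\kappa=1$ these are the distribution relations, and the primitivity argument below is Kubert's [Ku]. We write $\det$ for the covolume of a lattice in its span.

**Lemma 5.** *Let $N=|X|$ and $d=\rho(n)N$. Then $\mathbb Z^X/R$ is free of rank $d$, and*
$$\log\det R\le\frac d2\sum_{q\mid n}\frac{\log(q+3)}{q-1}.$$

*Proof.* We use induction on the number of prime factors of $n$. The case $n=1$ is trivial.

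Write $n=n'q$. Split $X$ into $X^0=\{j\in X:q\mid j\}$ and $X^1=X\setminus X^0$. Both sets are $n'$-admissible, and $|X^0|=N/q$. Put $R^i=R_{n'}(X^i)$ and let $V^i$ be its real span. By induction $R^0$ and $R^1$ are primitive, with coranks $d/(q-1)$ and $d$ respectively.

For $j\in X^0$ define
$$F[j]=[qj],\qquad I[j]=\sum_{i=1}^{q-1}[j+ik/q],\qquad T=(1-\kappa F)+I .$$
Then $F$ permutes the basis of $\mathbb R^{X^0}$. The map $I:\mathbb R^{X^0}\to\mathbb R^{X^1}$ multiplies lengths by $\sqrt{q-1}$. Hence $T$ is injective and $\|T\|^2\le4+(q-1)=q+3$. Since $r_q(j)$ depends only on $j$ modulo $k/q$,
$$R=(R^0\oplus R^1)+T\,\mathbb Z^{X^0}.$$

For $j\in X^1$, let $j^0$ be the unique element of $X^0$ congruent to $j$ modulo $k/q$. The adjoint of $I$ is given by $I^*[j]=[j^0]$. For primes $q'\mid n'$, the definitions give
$$Fr_{q'}(j)=r_{q'}(qj),\qquad Ir_{q'}(j)=\sum_{i=1}^{q-1}r_{q'}(j+ik/q),\qquad I^*r_{q'}(j)=r_{q'}(j^0).$$
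So $T$ maps $V^0$ into $V^0\oplus V^1$. It also maps the orthogonal complement of $V^0$ in $\mathbb R^{X^0}$ into $(V^0\oplus V^1)^\perp$.

Let $\Pi$ be the orthogonal projection onto $(V^0\oplus V^1)^\perp$. It follows that $\Pi R=T(\Pi\,\mathbb Z^{X^0})$. By primitivity, the kernel of $\Pi$ on $R$ is $R^0\oplus R^1$, and $\Pi\,\mathbb Z^{X^0}$ has rank $d/(q-1)$ and covolume $1/\det R^0$. Thus $R$ has corank $d$, and
$$\det R=\det R^0\cdot\det R^1\cdot\det\Pi R\le(q+3)^{d/(2(q-1))}\det R^1 .$$
The inductive bound for $\det R^1$ now gives the stated inequality.

It remains to prove freeness. Order the $j\in X$ first by the number of primes $q\mid n$ with $q\nmid j$, and then by the number with $j\equiv1\pmod q$. If $j\equiv1\pmod q$, then $r_q(j)$ expresses $[j]$ in terms of strictly earlier elements. So $\mathbb Z^X/R$ is generated by those $[j]$ with $j\not\equiv1\pmod q$ for all $q\mid n$. There are $d$ of these, and an abelian group of rank $d$ with $d$ generators is free. ∎

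For a vector $z=(z_j)_{j\in X}$ of complex numbers of modulus one and $m\in\mathbb Z^X$, write $z^m=\prod_j z_j^{m_j}$. Given $s\ge1$, let $m$ be random, with independent coordinates and $\mathbb P(m_j=u)$ proportional to $e^{-\pi u^2/s^2}$. Put
$$W(z)=\mathbb E\,z^m .$$
As in the resonance method, we will use the fact that $W$ has nonnegative Fourier coefficients.

**Lemma 6.** *Let $0<\varepsilon<1/10$. There is $s=s(\varepsilon)$ such that the following hold for every sufficiently large primorial $n$ and every $n$-admissible $X$ of size $N$.*

(a) $\mathbb P(m\in R)\ge e^{-(\beta+\varepsilon)N}$.

(b) *$W$ is positive, and $W(z)\ge e^{-N}$ implies $\Re\sum_jz_j\ge(1-\varepsilon)N$.*

*Proof.* Choose $s$ with $11/s^2\le\varepsilon$ and $3e^{-\pi s^2}\le\varepsilon/2$. Poisson summation gives
$$\sum_{m\in R}e^{-\pi\|m\|^2/s^2}\ge\frac{s^{N-d}}{\det R},\qquad\sum_{u\in\mathbb Z}e^{-\pi u^2/s^2}\le s\bigl(1+3e^{-\pi s^2}\bigr).$$
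By Lemma 5,
$$-\frac1N\log\mathbb P(m\in R)\le\rho(n)\log s+\frac{\rho(n)}2\sum_{q\le y}\frac{\log(q+3)}{q-1}+\frac\varepsilon2 .$$
By Mertens' theorems, $\rho(n)\sim e^{-\gamma}/\log y$ and the sum is $\log y+O(1)$. The right side therefore tends to $\beta+\varepsilon/2$. This proves (a).

For $|\alpha|\le1/2$, Poisson summation also gives
$$0<\mathbb E\,e(m_j\alpha)=\frac{\sum_ue^{-\pi s^2(\alpha+u)^2}}{\sum_ue^{-\pi s^2u^2}}\le2e^{-\pi s^2\alpha^2}.$$
Write $z_j=e(\alpha_j)$ with $|\alpha_j|\le1/2$. If $W(z)\ge e^{-N}$, then $\pi s^2\sum\alpha_j^2\le(1+\log2)N$. Hence
$$\sum_j(1-\Re z_j)\le2\pi^2\sum_j\alpha_j^2\le11N/s^2\le\varepsilon N.\qquad∎$$

## 3. Small subgroups

*Proof of Theorem 2.* Apply Lemma 6 with a small $\varepsilon'\le\varepsilon$, taking $X=\mathbb Z/n\mathbb Z$ and $\kappa=0$. Since $1/\beta=2e^\gamma$, we can choose $\varepsilon'$ so that the hypothesis gives $p\ge2e^{(\beta+\varepsilon')n}$ for large $n$.

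Let $g$ generate $G$, and put $z(a)_j=e(ag^j/p)$. We have $\sum_{i=0}^{q-1}g^{j+in/q}=0$ in $\mathbb F_p$, so $z(a)^m=1$ for $m\in R$. By orthogonality,
$$\sum_{a\bmod p}W(z(a))=p\;\mathbb P\Bigl(\sum_jm_jg^j=0\Bigr)\ge p\,e^{-(\beta+\varepsilon')n}.$$
The term $a=0$ equals $1$. So some $a\ne0$ has $W(z(a))\ge\frac12e^{-(\beta+\varepsilon')n}\ge e^{-n}$. Now apply Lemma 6(b). ∎

*Proof of Proposition 3.* For large $n$ we have $p>n$, so $2$ has order $n$ modulo $p$. The integer $A=\prod_{q\mid n}(2^{n/q}-1)$ is prime to $p$. It is divisible by $\prod_{d\mid n,\,d<n}\Phi_d(2)=(2^n-1)/p$, because the same divisibility holds for polynomials. Hence $A/(2^n-1)=a/p$ with $p\nmid a$.

Expand $A=\sum_i\pm2^{b_i}$, a sum of $2^{\omega(n)}$ terms. Then
$$\sum_{j=0}^{n-1}\operatorname{dist}\Bigl(\frac{a2^j}p,\mathbb Z\Bigr)\le\sum_i\sum_{j=0}^{n-1}\frac{2^{(b_i+j)\bmod n}}{2^n-1}=2^{\omega(n)} .$$
Finally, use $|e(x)-1|\le2\pi\operatorname{dist}(x,\mathbb Z)$. ∎

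## 4. Proof of Theorem 1

Fix $0<\varepsilon<1/10$, and then fix $s$ and a primorial $n$ as in Lemma 6. Implied constants may depend on these and on $\theta$.

### The exponent

Let $\ell\to\infty$ through primes $\ell\equiv-1\pmod{4n}$, and put $k=n\ell$. By quadratic reciprocity, every $q\mid n$ is a square modulo $\ell$, while $-1$ is not. Therefore
$$X=\Bigl\{j\in\mathbb Z/k\mathbb Z:\ \Bigl(\frac j\ell\Bigr)=1\Bigr\}$$
is $n$-admissible and disjoint from $-X$. Its size is $N=(k-n)/2$. Take $\kappa=1$, and define $P$ by
$$P^{1-\theta}=e^{(\beta+2\varepsilon)N}. \tag{2}$$

### The primes

Let
$$K=\mathbb Q\bigl(\zeta_{2k},\ q^{1/k}:q\mid n\bigr)\subset\mathbb C .$$
This field is Galois over $\mathbb Q$, has degree $k^{O(1)}$, and is unramified outside $k$. The standard discriminant bound [S, §1] gives $\log|d_K|\le k^{O(1)}$.

Let $\mathfrak P$ be a prime of $K$ whose norm is a rational prime $p\in[P,2P]$. Then $p\equiv1\pmod{2k}$, and in particular $p\equiv 1\pmod 4$. The $k$th power residue symbol at $\mathfrak P$ is a character $\chi$ of $\mathbb F_p^*$ of order $k$. By the choice of $K$,
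$$\chi(-1)=1,\qquad\chi(q)=1\quad(q\mid n).$$

Let $a$ be a quadratic nonresidue modulo $p$. For $j\not\equiv0\pmod k$ put
$$g_j=-p^{-1/2}\sum_{x\in\mathbb F_p^*}\chi^j(x)e(x/p),\qquad z_j=\bar\chi^j(a)\,g_j .$$
These numbers have modulus one, and $g_{-j}=g_j^{-1}$ and $z_{-j}=z_j^{-1}$. Gauss's evaluation of the quadratic sum gives $g_{k/2}=-1$, so $z_{k/2}=1$. Moreover,
$$S_k(a,p)=-\sqrt p\,\sum_{j\ne0}z_j. \tag{3}$$

For $q\mid n$ and $j\in X$, the Hasse–Davenport product formula [BEW, §11.3] reads
$$\prod_{i=0}^{q-1}z_{j+ik/q}=\bar\chi^{qj}(q)\;z_{qj}\prod_{i=1}^{q-1}z_{ik/q}.$$
(Each side contains $q$ Gauss sums, so the normalisations cancel. So do the twists by $a$.) The last product is $1$, because its factors pair off when $q$ is odd and $z_{k/2}=1$. Also $\chi(q)=1$. Thus $z=(z_j)_{j\in X}$ satisfies
$$z^m=1\qquad\text{for all }m\in R. \tag{4}$$

### Averaging

Fix a smooth function $f\ge0$ supported in $[1,2]$ with $\int f=1$. For a function $\Psi$ of the pair $(\mathfrak P,a)$, set
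$$\mathcal A(\Psi)=\frac1P\sum_{\mathfrak P}f(p/P)\log p\cdot\mathbb E_a\Psi(\mathfrak P,a).$$
Here $\mathfrak P$ runs over the primes just described, and $a$ is uniform among the nonresidues.

We use Weil's theorem [W] in the following form. Suppose $j_1,\dots,j_t$ are nonzero modulo $k$ and have sum zero. Then the signed Jacobi sum
$$J(\mathfrak p)=(-1)^t\sum_{x_1+\dots+x_{t-1}=-1}\chi_{\mathfrak p}^{j_1}(x_1)\cdots\chi_{\mathfrak p}^{j_{t-1}}(x_{t-1})$$
is an algebraic Hecke character of $\mathbb Q(\zeta_k)$ with modulus $k^2$. The exponents in its infinity type lie in $[0,t]$.

At our primes, $g_{j_1}\cdots g_{j_t}=J(\mathfrak p)\,p^{1-t/2}$, where $\mathfrak p$ lies below $\mathfrak P$. Composing with the norm from $K$ gives
$$g_{j_1}\cdots g_{j_t}=\psi(\mathfrak P). \tag{5}$$
Here $\psi$ is a unitary Hecke character of $K$ with modulus $k^2$. Its archimedean components have the form $w\mapsto(w/|w|)^b$ with $|b|\le t$. For the empty product, $\psi$ is principal.

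The analytic conductor of $\psi$ has logarithm at most $k^{O(1)}\log(t+2)$. So $L(s,\psi)$ has $\ll k^{O(1)}\log(t+|v|+2)$ nontrivial zeros with imaginary part in $[v,v+1]$. The explicit formula [IK, Chapter 5] and $\mathrm Z(\theta)$ give
$$\mathcal A(\psi)=\delta_\psi+O\bigl(k^{O(1)}P^{\theta-1}\log(t+2)\bigr), \tag{6}$$
where $\delta_\psi=1$ if $\psi$ is principal and $\delta_\psi=0$ otherwise. Prime powers and primes of higher degree contribute $O(k^{O(1)}P^{-1/2})$, which is absorbed. In particular $\mathcal A(1)=1+o(1)$.

Now let $m\in\mathbb Z^X$ and put $u=\sum_jjm_j \bmod k$. Averaging over nonresidues gives
$$\mathbb E_az^m=\begin{cases}g^m,&u=0,\\ -g^m=g^m g_{k/2},&u=k/2,\\ 0,&\text{otherwise.}\end{cases}$$
Since $g_j^{-1}=g_{-j}$, the first two expressions have the form (5) with $t\le\|m\|_1+1$. The main term in (6) is never negative, so we need not decide which characters are principal. Together with (4), this shows that for every $m$,
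$$\Re\,\mathcal A(z^m)\ge\mathbf 1_{m\in R}-O\bigl(k^{O(1)}P^{\theta-1}\log(\|m\|_1+3)\bigr).$$

Take the expectation over $m$, noting that $\mathbb E\|m\|_1\ll k$. By Lemma 6(a) and (2),
$$\mathcal A(W(z))\ge e^{-(\beta+\varepsilon)N}-O\bigl(k^{O(1)}e^{-(\beta+2\varepsilon)N}\bigr).$$
Hence, for large $\ell$, some pair $(\mathfrak P,a)$ has $W(z)\ge e^{-N}$.

For this pair, apply Lemma 6(b). Only $n-1$ nonzero indices lie outside $X\cup(-X)$, so (3) gives
$$k-1\ge-\frac{S_k(a,p)}{\sqrt p}\ge(1-\varepsilon)(k-n)-n .$$
By (2), $k/\log p\to2(1-\theta)/(\beta+2\varepsilon)$ as $\ell\to\infty$.

Now let $\varepsilon\to0$, choosing $\ell$ large enough for each $\varepsilon$. This gives the required sequence. Along it, $k$ and $p/k$ tend to infinity, and
$$\frac{|S_k(a,p)|^2}{2kp\log kp}\sim\frac k{2\log p}\longrightarrow2e^\gamma(1-\theta).$$
The limit exceeds $1$ when $\theta<1-\beta$, and it equals $e^\gamma$ when $\theta=1/2$. ∎

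## 5. Proof of Theorem 4

We use the slicing theorem of Klartag and Lehec [KL], which builds on a bound of Guan. It states that there is an absolute $C_1$ such that a uniform random point $U$ of any convex body $D\subset\mathbb R^d$ satisfies
$$(\det\operatorname{Cov}U)^{1/d}\le C_1\operatorname{vol}(D)^{2/d}.$$
The idea of applying slicing to Voronoi cells appears in [RS].

### Step 1: the cyclotomic lattice

Identify $\zeta_q^i$ with the projection of the $i$th basis vector of $\mathbb R^q$ onto the hyperplane of coordinate sum zero. This makes $\mathbb Z[\zeta_q]$ a lattice of covolume $q^{-1/2}$. For a primorial $n$, the tensor product $\Lambda_n=\mathbb Z[\zeta_n]=\bigotimes_{q\mid n}\mathbb Z[\zeta_q]$ is then a Euclidean lattice of rank $d=\varphi(n)$. It satisfies
$$\det\Lambda_n=e^{-dL(n)/2},\quad\text{where }L(n)=\sum_{q\mid n}\frac{\log q}{q-1},\qquad\text{and}\qquad\sum_{\zeta\in\mu_n}\langle\zeta,v\rangle^2=\|v\|^2 .$$

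The product of the symmetric groups $S_q$, $q\mid n$, acts on $\Lambda_n$ by isometries. This action is an outer tensor product of standard representations, so it is absolutely irreducible.

Let $U$ be uniform on the Voronoi cell of $\Lambda_n$. It has mean zero, and its covariance is scalar by Schur's lemma. The slicing theorem therefore gives
$$\mathbb E\|U\|^2\le C_1\,d\,e^{-L(n)}. \tag{7}$$

### Step 2: adding one prime loses little entropy

Let $\xi$ be a sum of $t\ge2$ independent uniform variables on $\{-1,0,1\}$. Its variance is $\sigma^2=2t/3\ge1$. With independent copies $\xi_\zeta$, put
$$Y_n=\sum_{\zeta\in\mu_n}\xi_\zeta\,\zeta\in\Lambda_n .$$
This vector has mean zero, and its covariance is $\sigma^2$ times the identity. We write $H$ for Shannon entropy and $h$ for differential entropy.

Let $q$ be the least prime not dividing $n$. Then $Y_{nq}=\sum_{i=0}^{q-1}\zeta_q^iY^{(i)}$, where the $Y^{(i)}$ are independent copies of $Y_n$. The minimal polynomial of $\zeta_q$ over $\mathbb Q(\zeta_n)$ is $1+x+\dots+x^{q-1}$. So $Y_{nq}$ determines all the differences $Y^{(i)}-Y^{(0)}$, and hence
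$$qH(Y_n)=H(Y_{nq})+H(Y^{(0)}\mid Y_{nq}). \tag{8}$$

Let $\bar Y$ be the average of the $Y^{(i)}$. Then $Y^{(0)}-\bar Y$ is a function of $Y_{nq}$. Take $U$ independent of everything else. Since the translates of the Voronoi cell tile space,
$$\begin{aligned}H(Y^{(0)}\mid Y_{nq})+\log\det\Lambda_n&=h(Y^{(0)}+U\mid Y_{nq})\\&=h(\bar Y+U\mid Y_{nq})\\&\le h(\bar Y+U)\\&\le\frac d2\log\Bigl(2\pi e\bigl(\sigma^2/q+C_1e^{-L(n)}\bigr)\Bigr).\end{aligned}$$
The last step uses (7) and the fact that a Gaussian maximises entropy for a given second moment.

By Mertens' theorem, $e^{L(n)}\ll q$. Hence $H(Y^{(0)}\mid Y_{nq})\le d\log(C_2\sigma)$ for an absolute $C_2\ge1$. Since $\rho(n)/q=\rho(n)-\rho(nq)$, equation (8) gives
$$\frac{H(Y_{nq})}{nq}\ge\frac{H(Y_n)}n-\bigl(\rho(n)-\rho(nq)\bigr)\log(C_2\sigma).$$
The losses telescope. So for all primorials $n\ge n_0$,
$$\frac{H(Y_n)}n\ge\frac{H(Y_{n_0})}{n_0}-\rho(n_0)\log(C_2\sigma). \tag{9}$$

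### Step 3: the starting value

Fix a primorial $n_0$ with $L(n_0)/2\ge1+\log C_2$, and let $d_0=\varphi(n_0)$. The vector $Y_{n_0}$ is the position after $t$ steps of a symmetric, irreducible, aperiodic random walk on $\Lambda_{n_0}$ with bounded steps. By the local central limit theorem, as $t\to\infty$,
$$\max_x\mathbb P(Y_{n_0}=x)\sim(2\pi\sigma^2)^{-d_0/2}\det\Lambda_{n_0}.$$
Fix $t$ so large that this maximum is at most $\sigma^{-d_0}\det\Lambda_{n_0}$. Then
$$H(Y_{n_0})\ge d_0\bigl(\log\sigma+L(n_0)/2\bigr).$$
The terms in $\log\sigma$ cancel in (9). We obtain $H(Y_n)\ge cn$ for all primorials $n\ge n_0$, where $c=\rho(n_0)>0$.

### Step 4: extracting a quasi-independent set

By Step 3, $Y_n$ takes at least $e^{cn}$ values. Adding $t$ to each coefficient, we get at least $e^{cn}$ distinct sums $\sum b_\zeta\zeta$ with $b\in\mathbb Z_{\ge0}^{\mu_n}$ and $\|b\|_1\le2tn$.

Order $\mathbb Z_{\ge0}^{\mu_n}$ first by $\|b\|_1$ and then lexicographically. Call $b$ *minimal* if it is the least vector with its sum. There are at least $e^{cn}$ minimal vectors with $\|b\|_1\le2tn$.

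The order is translation invariant. So if $b$ is minimal and $0\le b'\le b$ coordinatewise, then $b'$ is minimal. In particular, the indicators of the subsets of $\operatorname{supp}b$ are minimal, and so have distinct sums. Thus the support of every minimal vector is quasi-independent.

The number of $b$ with $\|b\|_1\le2tn$ and support of size at most $\delta n$ is
$$\sum_{j\le\delta n}\binom nj\binom{2tn}j\le\Bigl(\frac{2te^2}{\delta^2}\Bigr)^{\delta n}.$$
This is less than $e^{cn}$ for a small absolute $\delta>0$. Hence $\mu_n$ contains a quasi-independent set $A$ with $|A|\ge\delta n$.

Finally, let $B$ be any finite set of roots of unity. Choose $M$ with $B\subset\mu_M$ whose radical is a primorial $n\ge n_0$. The numbers $\zeta_M^i$, $0\le i<M/n$, form a basis of $\mathbb Q(\zeta_M)$ over $\mathbb Q(\zeta_n)$. So $A'=\bigcup_i\zeta_M^iA$ is quasi-independent and has at least $\delta M$ elements.

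Every rotation $\zeta A'$ with $\zeta\in\mu_M$ is quasi-independent. The average of $|B\cap\zeta A'|$ over these rotations is at least $\delta|B|$, which proves the first assertion. Pisier's theorem gives the second. ∎
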